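\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\AG}{\mathcal{G}}

\title{Jump inequalities and almost everywhere convergence for multiple ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The averages
\[
\frac1N\sum_{n=1}^N f_1(T^nx)f_2(T^{2n}x)\cdots f_k(T^{kn}x)
\]
entered ergodic theory with Furstenberg's proof of Szemer\'edi's theorem \cite{Fur}. That proof needs only a lower bound for their integrals. It left open whether they converge, either in norm or almost everywhere.

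Norm convergence was proved by Host and Kra \cite{HK} and by Ziegler \cite{Zie} for one transformation, by Tao \cite{Tao} for commuting transformations, and by Walsh \cite{Wal} for polynomial sequences in nilpotent groups. Zorin-Kranich \cite[Theorem 2.2]{ZK} carried Walsh's theorem over to polynomial maps on arbitrary amenable groups, with a bound on the rate of metastability. Avigad and Rute \cite{AR} asked for bounds on the number of jumps of multiple averages. For linear iterates of commuting transformations such bounds were obtained in \cite{DKST} for two transformations, in \cite{DST} for three, and in \cite{DDRST} for any number. Our first result, Theorem~\ref{thm:mean}, bounds the number of $\epsilon$-jumps by a power of $1/\epsilon$ in the full generality of \cite{ZK}.

Much less has been known about almost everywhere convergence. The case $k=2$ is due to Bourgain \cite{Bou90}, and variational estimates for it to Do, Oberlin, and Palsson \cite{DOP}. Longer averages were treated for special classes of systems, among them K-systems \cite{DL}, certain weakly mixing systems \cite{Ass}, and distal systems \cite{HSY}. Polynomial iterates of distinct degrees were treated in \cite{KMT,KMPWW}. Recent preprints of OpenAI \cite{OA1,OA2} obtain the case $k=3$ for all systems and the case of arbitrary $k$ for mixing systems. To our knowledge the case $k\geq4$ has remained open, even for weakly mixing systems.

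Our main result, Theorem~\ref{thm:main}, is that \emph{the above averages converge almost everywhere for every $k$ and every invertible measure-preserving transformation}. It comes with a polynomial bound on the number of jumps. The proof uses neither structure theory nor Fourier analysis, and it does not depend on the results just mentioned.

Both proofs rest on Walsh's observation that a dual function at a large scale looks, from a small scale, like an average of simpler products. We exploit it through the Cauchy--Schwarz inequality, in the spirit of \cite{DKT}, and use the hypergraph coordinates of \cite{Tao}. The idea of comparing orbit segments on which different scales are active goes back to the Bourgain--Furstenberg--Katznelson--Ornstein proof of the return times theorem \cite[Appendix]{Bou89}.

In the pointwise problem the dual functions are built from sparse sets, and the simpler products then depend on the base point through finite labels. The new ingredient is a way to simulate these labels at a cost that is polynomial in the \emph{logarithm} of the number of their values. It combines Doob's inequality with conditioning on a random sample, a device familiar from exchangeable arrays \cite{Aus} and correlation rounding \cite{RT}, and it was suggested by lower bounds for simultaneous messages \cite{BGKL}. The logarithmic loss is then absorbed by chaining.

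We do not prove the Furstenberg--Bergelson--Leibman conjecture \cite{BL}, which predicts almost everywhere convergence in Walsh's setting, nor its special case of linear iterates of commuting transformations. The obstacle is identified at the end of \S\ref{sec:line}. We make no claim that our exponents are optimal. For linear iterates of commuting transformations, the exponent in \cite{DDRST} is better than that in Theorem~\ref{thm:mean}.

\subsection*{Summary}
Section~\ref{sec:mean} contains the jump inequality in norm for polynomial maps on amenable groups. Section~\ref{sec:pointwise} contains the pointwise jump inequality for powers of one transformation. The two sections are logically independent, but the first shows the basic argument in its simplest form.

All functions are real-valued. We write $\E$ for normalized averages and $[N]=\{1,\dots,N\}$. A sequence $(A_N)$ \emph{has $J$ $\epsilon$-jumps} if there are $N_1<N_1'\leq N_2<\dots<N_J'$ such that $A_{N_i}$ and $A_{N_i'}$ are at distance at least $\epsilon$ for each $i$.

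\section{Mean convergence}\label{sec:mean}

We use the setting of \cite[Chapter 2]{ZK}. Let $\AG$ be a locally compact amenable group with left Haar measure $|\cdot|$. Let $G$ be a filtered nilpotent group of operators induced by measure-preserving transformations of a probability space $X$. A \emph{system} is a tuple $\mathbf g=(g_0,\dots,g_j)$ of measurable maps $\AG\to G$ with $g_0\equiv1$. For a set $I\subset\AG$ of finite positive measure put
\[
A_I=A_I[f_0,\dots,f_j]=\E_{n\in I}\prod_{l=0}^jg_l(n)f_l .
\]

\begin{definition}
Pairs of sets $(I_i,I_i')$, $i\in[J]$, are \emph{separated} if each of the sets $I_i,I_i'$ can be written as $a\Phi$, where $a\in\AG$ and
\[
|n\Phi\,\triangle\,\Phi|\leq2^{l-i}|\Phi|\quad\text{for all }l<i\text{ and }n\in I_l\cup I_l'.
\]
\end{definition}

\begin{theorem}\label{thm:mean}
Let $g_1,\dots,g_j$ be polynomial and $f_0,\dots,f_j$ be bounded by one. Then for all separated pairs
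\[
\sum_{i=1}^J\|A_{I_i}-A_{I_i'}\|_1\leq6J^{1-2^{-c}},
\]
where $c$ depends only on $j$ and the length of the filtration.
\end{theorem}

In particular, at most $(6/\epsilon)^{2^c}$ separated pairs can satisfy $\|A_{I_i}-A_{I_i'}\|_1\geq\epsilon$. This contains \cite[Theorem 2.2]{ZK}. Indeed, if the averages along a shifted F\o lner net $(a_\alpha\Phi_\alpha)$ were not Cauchy, or if two such nets gave different limits, then we could choose arbitrarily many such pairs recursively. Since the averages are bounded, convergence in $L^1$ and in $L^2$ are equivalent.

For $\AG=\Z^d$ the whole sequence $(A_{[N]^d})_N$ has $O_d(\epsilon^{-1}(6/\epsilon)^{2^c})$ $\epsilon$-jumps in $L^1$. This is because an $\epsilon$-jump increases $N$ by a factor of at least $1+\epsilon/(2d)$, so that retaining one jump in every $O_d(1/\epsilon)$ gives separated pairs. Hence this sequence has bounded $r$-variation in $L^1$ for $r>2^c+1$, and in $L^2$ for $r>2^{c+1}+2$.

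\subsection{Complexity}
We recall Walsh's notion of complexity in the form given in \cite[\S2.2]{ZK}. For $a,b\in\AG$, the \emph{$(a,b)$-reduction} of $\mathbf g$ is the system obtained on replacing $g_j$ by the maps
\[
\langle g_j|g_l\rangle_{a,b}(n)=g_j(n)g_j(anb)^{-1}g_l(anb),\qquad0\leq l<j .
\]
The system $(1)$ has complexity $0$. A system has complexity at most $c$ if one of the following holds.
\begin{enumerate}
\item All its reductions have complexity at most $c-1$.
\item There is a system of complexity at most $c$ such that each member of the given system is a member of that system multiplied on the right by a constant in $G$.
\end{enumerate}
We use the following fact, proved in \cite[\S2.2]{ZK}: the complexity of a polynomial system is bounded in terms of $j$ and the length of the filtration.

\subsection{Counting jumps}
\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $V_c$ be the supremum of the left-hand side over systems of complexity at most $c$, functions bounded by one, and families of at most $J$ separated pairs. Clearly $V_0=0$. The second rule above produces no new averages, because constants can be absorbed into the functions and functions attached to the same map can be multiplied together. So we may assume that all reductions of $\mathbf g$ have complexity at most $c-1$.

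Let $b_i$ be the sign of $A_{I_i}-A_{I_i'}$, and put
\[
D_{I,i}=\E_{m\in I}\,g_j(m)^{-1}\Big(b_i\prod_{l<j}g_l(m)f_l\Big),\qquad\sigma_i=D_{I_i,i}-D_{I_i',i}.
\]
For every bounded $\phi$ we have
\[
\langle\sigma_i,\phi\rangle=\big\langle b_i,(A_{I_i}-A_{I_i'})[f_0,\dots,f_{j-1},\phi]\big\rangle .
\]
Thus the sum to be estimated equals $\langle\sum_i\sigma_i,f_j\rangle\leq\|\sum_i\sigma_i\|_2$.

Fix $i$ and let $I=a\Phi$ be one of $I_i,I_i'$. If $i'<i$ and $n\in I_{i'}\cup I_{i'}'$, then replacing $\Phi$ by $n\Phi$ gives
\[
\Big\|g_j(n)D_{I,i}-\E_{m\in\Phi}\prod_{l<j}\langle g_j|g_l\rangle_{a,m}(n)\tilde f_l\Big\|_\infty\leq2^{i'-i},
\]
where $\tilde f_0=b_if_0$ and $\tilde f_l=f_l$ for $l>0$. For each $m$ the product on the left, multiplied by $\prod_{l<j}g_l(n)f_l$, is the integrand of an average for the $(a,m)$-reduction of $\mathbf g$. Therefore $\sum_{i'<i}|\langle\sigma_{i'},D_{I,i}\rangle|\leq V_{c-1}+2$. Expanding $\|\sum_i\sigma_i\|_2^2$, we obtain
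\[
V_c^2\leq4J+4J(V_{c-1}+2).
\]
The bound $V_c\leq6J^{1-2^{-c}}$ follows by induction on $c$.
\end{proof}

\section{Pointwise convergence}\label{sec:pointwise}

Fix non-zero integers $\ell_1,\dots,\ell_k$. From now on $C$, $c$, and the constants implied by $\lesssim$ and $O(\cdot)$ are positive and depend only on these integers. They may change from line to line. For an invertible measure-preserving transformation $T$ of a probability space $(X,\mu)$ write
\[
A_N(x)=\frac1N\sum_{n=1}^N\prod_{i=1}^kf_i(T^{\ell_in}x).
\]

\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_k$ be bounded by one and $0<\delta\leq1/2$. Then
\[
\mu\{x:(A_N(x))_N\text{ has more than }\delta^{-C}\ \delta\text{-jumps}\}\leq\delta .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
If $f_i\in L^{p_i}(X)$, $1\leq p_i\leq\infty$, and $\sum_i1/p_i\leq1$, then $A_N(x)$ converges for almost every $x$. If the functions $f_i$ are bounded, then $(A_N(x))_N$ has finite $r$-variation almost everywhere for every $r>C$.
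\end{corollary}

The plan is as follows. Call a family of jumps sparse if, at every scale, few points of any interval are in the middle of a jump. Proposition~\ref{prop:line} shows that sparse jumps contribute little, up to a factor that is logarithmic in the number of scales involved. It is deduced from a statement about cubes in $\Z^k$, which is proved by induction using the simulation result of \S\ref{sec:sim}. We then apply it twice: first to count the jumps that are not sparse, and then to sum over all degrees of sparseness.

\subsection{Martingale estimates}
Let $\Omega$ be a finite set with the uniform probability measure and a finite filtration $\F_0\subset\F_1\subset\cdots$. Let $I_i(\xi)$ be the atom of $\F_i$ that contains $\xi$. A \emph{label} is a map to a finite alphabet. It has \emph{size} at most $H$ if the alphabet has at most $e^H$ letters. Throughout, $H\geq2$ and $0<\delta\leq1/2$. For labels $Y,Z$ on $\Omega$ put
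\[
\pi_i(Y|Z)(\xi)=\Prob\big(Y=Y(\xi)\bigm|Z=Z(\xi),\ I_i(\xi)\big).
\]

\begin{lemma}\label{lem:mart}
Let $Y$ have size at most $H$, let $Z$ be a function of a label $Z'$, let $L\geq1$ be an integer, and let $K\geq1$.
\begin{enumerate}
\item[(a)] Outside a set of probability at most $e^{H-L}$ we have $\pi_i(Y|Z)\geq e^{-L}$ for all $i$.
\item[(b)] Outside a set of probability at most $(L+1)/K$, for all $i\leq i'$ and $\lambda\in\{0,\dots,L\}$,
\[
\pi_i(Y|Z)\geq e^{-\lambda}\implies\pi_{i'}(Y|Z')\geq e^{-\lambda}/K .
\]
\item[(c)] There are probability distributions $q(\cdot|z,t)$ on the alphabet of $Y$, indexed by the values $z$ of $Z$ and by $t\in\Omega$, such that for $\xi$ outside a set of probability $O(H/K)$,
\[
\pi_i(Y|Z)(\xi)\leq Kq(Y(\xi)|Z(\xi),t)\quad\text{for all }i\text{ and all }t\in I_i(\xi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For each letter $a$ the sequence $p_i^a=\Prob(Y=a|Z,\F_i)$ is a martingale. Stopping when it first falls below $e^{-L}$ shows that $\Prob(Y=a,\ \min_ip_i^a<e^{-L})\leq e^{-L}$. Summing over $a$ gives (a).

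Let $i_a$ be the first time at which $p^a_i\geq e^{-\lambda}$. By Doob's inequality,
\begin{equation}\label{eq:doob}
\Prob(i_a<\infty)\leq e^\lambda\,\Prob(Y=a).
\end{equation}
Let $i_a'$ be the first time $i\geq i_a$ at which $\Prob(Y=a|Z',\F_i)<e^{-\lambda}/K$. This is a stopping time for the filtration generated by $Z'$ and $(\F_i)$, so
\[
\Prob(Y=a,\ i_a'<\infty)\leq e^{-\lambda}K^{-1}\Prob(i_a<\infty)\leq\Prob(Y=a)/K .
\]
Summing over $a$ and $\lambda$ gives (b).

Using \eqref{eq:doob} for $\lambda=0,\dots,\lceil H\rceil$, we get $\E\sum_a\max_ip_i^a\lesssim H$. Hence $\sum_a\max_ip_i^a(\xi)\leq K$ outside a set of probability $O(H/K)$. Put $p_i^a(z,t)=\Prob(Y=a|Z=z,I_i(t))$, with the value $0$ if the condition is void. Let $i_0$ be the largest index such that $\sum_a\max_{i\leq i_0}p_i^a(z,t)\leq K$. Choose a probability distribution with $Kq(a|z,t)\geq\max_{i\leq i_0}p_i^a(z,t)$. If $\xi$ is not exceptional, $z=Z(\xi)$, and $t\in I_i(\xi)$, then $p_{i'}^a(z,t)=p_{i'}^a(\xi)$ for all $i'\leq i$. Thus $i\leq i_0$, which proves (c).
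\end{proof}

The next lemma says that, once enough random labels have been revealed, one more tells little about $Y$. The point is that this holds at all times simultaneously.

\begin{lemma}\label{lem:pin}
There are positive integers $L,M,K\leq(H/\delta)^C$ with the following property. Let $Y$ have size at most $H$ and let $(R_\gamma)$ be a finite family of labels of any size. Choose indices $\gamma_0,\dots,\gamma_{LM}$ independently and uniformly, and put $Z_m=(R_{\gamma_1},\dots,R_{\gamma_{mM}})$. Then, with probability at least $1-\delta$ in $\xi$ and the indices, for every $i$ there is an $m\in\{0,\dots,L-1\}$ such that
\[
\pi_i(Y|Z_m,R_{\gamma_0})\leq K\pi_i(Y|Z_m).
\]
\end{lemma}

\begin{proof}
Choose $L\lesssim H/\delta$ with $(L+1)e^{H-L}\leq\delta/3$. By Lemma~\ref{lem:mart}(a), outside probability $\delta/3$ we have $\pi_i(Y|Z_m)\geq e^{-L}$ for all $i$ and all $m\leq L$.

For $m<L$, $\lambda\in\{0,\dots,L\}$, and $j\in\{0\}\cup(mM,(m+1)M]$, let $i_j$ be the first time at which $\pi_i(Y|Z_m,R_{\gamma_j})\geq e^{-\lambda}$. Conditionally on $\xi$ and $\gamma_1,\dots,\gamma_{mM}$, these $M+1$ times are independent and identically distributed. So $i_0$ is strictly smaller than all the others with probability at most $1/(M+1)$. Taking $M=\lceil3L(L+1)/\delta\rceil$, we exclude this for all $m,\lambda$ at the cost of probability $\delta/3$.

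Finally, apply Lemma~\ref{lem:mart}(b) with $Z=(Z_m,R_{\gamma_j})$ and $Z'=Z_{m+1}$, for all $m<L$ and $mM<j\leq(m+1)M$. With the constant $K_0=\lceil3LM(L+1)/\delta\rceil$, this excludes a further probability $\delta/3$.

On the remaining event, suppose that $\pi_i(Y|Z_m,R_{\gamma_0})\geq e^{-\lambda}$. Then $i_j\leq i_0\leq i$ for some $j\neq0$, and hence $\pi_i(Y|Z_{m+1})\geq e^{-\lambda}/K_0$. Together with the lower bound $e^{-L}$, this gives
\[
\pi_i(Y|Z_m,R_{\gamma_0})\leq eK_0\,\pi_i(Y|Z_{m+1})\quad\text{for all }i\text{ and }m<L .
\]
Since $\pi_i(Y|Z_0)\geq e^{-L}$ and $\pi_i(Y|Z_L)\leq1$, for each $i$ there is an $m<L$ with $\pi_i(Y|Z_{m+1})\leq e\,\pi_i(Y|Z_m)$.
\end{proof}

\subsection{Simulation of local labels}\label{sec:sim}
Let $V$ be a set with at most $k$ elements and $\Gamma=\prod_{v\in V}\Gamma_v$ a product of finite sets, with the uniform measure. For $g\in\Gamma$ and $S\subset V$ write $g_S=(g_v)_{v\in S}$. Let $\K$ be a family of subsets of $V$ that is closed under taking subsets.

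A \emph{$\K$-local label} of size at most $H$ is a tuple $Y=(Y_S)_{S\in\K}$ of labels of size at most $H$ on $\Omega\times\Gamma$ such that $Y_S(\xi,g)$ depends only on $\xi$ and $g_S$. A \emph{strategy} for $Y$ is a tuple $\alpha=(\alpha_S)_{S\in\K}$, where $\alpha_S$ maps $\Gamma$ to the alphabet of $Y_S$ and depends only on $g_S$.

For a fixed $i$, drawing $\xi$ from $I_i(t)$ produces the random strategy $Y(\xi,\cdot)$. We need one random strategy that serves for all $i$.

\begin{proposition}\label{prop:sim}
Let $Y$ be a $\K$-local label of size at most $H$. Then there are a set $E\subset\Omega\times\Gamma$ of probability at least $1-\delta$, a number $K\leq(H/\delta)^C$, and random strategies $\alpha^t$, $t\in\Omega$, such that
\[
\Prob_\xi\big((\xi,g)\in E,\ Y(\xi,g)=a\bigm|\xi\in I_i(t)\big)\leq K\,\Prob(\alpha^t(g)=a)
\]
for all $t,i,g,a$.
\end{proposition}

\begin{proof}
We use induction on the number of members of $\K$, the empty family being trivial. Let $S$ be a maximal member, $\K'=\K\setminus\{S\}$, and $R=(Y_{S'})_{S'\in\K'}$. All conditional probabilities below are taken in $\xi$, with $g$ fixed. The numbers $L,M,K_1,K_2,K_3$ will be at most $(H/\delta)^C$.

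For each $g_S$ apply Lemma~\ref{lem:pin} to $Y_S$ and the labels $R_\gamma=R(\cdot,g_S,\gamma)$, where $\gamma\in\prod_{v\notin S}\Gamma_v$, with $g_{V\setminus S}$ in the role of $\gamma_0$. By averaging we can fix $\gamma_1,\dots,\gamma_{LM}$, independently of $g$, so that for $(\xi,g)$ outside a set of probability $\delta/4$,
\begin{equation}\label{eq:good1}
\text{for every }i\text{ there is }m<L\text{ with }\pi_i(Y_S|Z_m,R)\leq K_1\pi_i(Y_S|Z_m).
\end{equation}
Here $Z_m$ depends only on $\xi$ and $g_S$. Lemma~\ref{lem:mart}(c) gives distributions $q_m(\cdot|z,t,g_S)$ such that, outside a set of probability $\delta/4$,
\begin{equation}\label{eq:good2}
\pi_i(Y_S|Z_m)\leq K_2\,q_m(Y_S|Z_m,t,g_S)\quad\text{for all }m<L,\ i,\ t\in I_i(\xi).
\end{equation}

The components of $Z_L$ that come from $Y_{S'}$ depend on $g$ only through $g_{S\cap S'}$, and $S\cap S'\in\K'$. Thus $(R,Z_L)$ can be regarded as a $\K'$-local label of size $O(LMH)$. Apply the induction hypothesis to it, with $\delta/(8L)$ in place of $\delta$. We obtain a set $E'$, a constant $K_3$, and random strategies $(R^t,Z_L^t)$, in which $Z_L^t$ depends only on $g_S$. By Doob's inequality, outside a set of probability $\delta/4$,
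\begin{equation}\label{eq:good3}
\Prob(E'|R,Z_m,\F_i)\geq1/2\quad\text{for all }m<L\text{ and all }i.
\end{equation}
Let $E$ be the set on which \eqref{eq:good1}, \eqref{eq:good2}, and \eqref{eq:good3} hold.

To define $\alpha^t$, draw $(R^t,Z_L^t)$, and draw $m\in\{0,\dots,L-1\}$ uniformly and independently. Then for each $g_S$ draw $\alpha_S^t(g_S)$ from $q_m(\cdot|Z_m^t(g_S),t,g_S)$, where $Z_m^t$ is the part of $Z_L^t$ that corresponds to $Z_m$. Put $\alpha^t=(\alpha_S^t,R^t)$.

Fix $t,i,g$ and values $a,r$. Every $\xi\in I_i(t)$ with $(\xi,g)\in E$, $Y_S=a$, and $R=r$ gives rise to an $m$ as in \eqref{eq:good1} and a value $z=Z_m(\xi,g_S)$. For each pair $(m,z)$ that arises in this way, the three inequalities at such a point $\xi$ give
\begin{align*}
&\Prob(Y_S=a,R=r,Z_m=z\mid I_i(t))\\
&\qquad\leq2K_1K_2\,q_m(a|z,t,g_S)\,\Prob(E',R=r,Z_m=z\mid I_i(t))\\
&\qquad\leq2K_1K_2K_3\,q_m(a|z,t,g_S)\,\Prob(R^t(g)=r,\ Z_m^t(g_S)=z).
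\end{align*}
Summing over these pairs gives the conclusion with $K=2LK_1K_2K_3$.
\end{proof}

We will use a version in which the scales are summed and the atoms are replaced by arbitrary windows in $\Z$.

\begin{corollary}\label{cor:sim}
Let $I\subset\Z$ be a dyadic interval. For $v\in V$ let $\iota_v$ be a label of size at most $H$ on $I\times\Gamma$ that does not depend on $g_v$, and let $\iota=(\iota_v)_{v\in V}$. Let $w_n\geq0$, $1\leq2^n\leq|I|$, be functions on $I\times\Gamma$ with $\sum_nw_n\leq2$. Define measures on $I$ by
\[
\nu_{g,t}(\xi)=\sum_nw_n(\xi,g)\,2^{-n}\,1_{|\xi-t|\leq2^{n+1}} .
\]
Then there are $1\leq K\leq(H/\delta)^C$ and random tuples $\alpha^t=(\alpha^t_v)_{v\in V}$, $t\in I$, of maps on $\Gamma$, with $\alpha_v^t$ independent of $g_v$, such that the probabilities $q_t(a|g)=\Prob(\alpha^t(g)=a)$ satisfy $q_t(a|g)\geq e^{-|V|H}/2$ and
\[
\E_{t\in I,\,g\in\Gamma}\sum_a\Big(\nu_{g,t}\{\iota(\cdot,g)=a\}-Kq_t(a|g)\Big)_+\leq\delta .
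\]
\end{corollary}

\begin{proof}
Embed $I$ in $\Omega=\Z/4|I|\Z$, extending $w_n$ by zero and $\iota$ by a constant. If $|\xi-t|\leq2^{n+1}$, then at least half of the translates of the dyadic grid put $\xi$ and $t$ in the same interval of length $2^{n+2}$. We average over the translates and mix the resulting strategies. Up to constant factors in $K$ and $\delta$, this reduces the problem to one filtration, to $t\in\Omega$, and to measures
\[
\nu_{g,t}(B)=\sum_i\E(w_i1_B|\F_i)(t),\qquad\sum_iw_i\leq1 .
\]
Apply Proposition~\ref{prop:sim} with $\K$ the family of proper subsets of $V$, attaching $\iota_v$ to $V\setminus\{v\}$. The part of $\nu_{g,t}$ that lies outside $E$ has average mass at most $\delta$.

Fix $g,a$ and let $B=\{\xi:(\xi,g)\in E,\ \iota(\xi,g)=a\}$. Put
\[
u_i=\E(w_i1_B|\F_i),\qquad p_i=\Prob(B|\F_i),\qquad s_i=\sum_{j\leq i}u_j/p_j,
\]
with $0/0=0$. Let $i_*$ be the first time at which $s_i>1/\delta$. Since $p_i(t)\leq Kq_t(a|g)$, we have $\sum_{i<i_*}u_i(t)\leq\delta^{-1}Kq_t(a|g)$. On the other hand,
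\[
\E\sum_{i\geq i_*}u_i\leq\Prob(B,\ i_*<\infty)\leq\delta\,\E\Big(1_B\sum_i\frac{u_i}{p_i}\Big)=\delta\,\E\sum_iu_i\leq\delta\,\Prob(B).
\]
Summing over $a$ gives the estimate, after renaming $K$ and $\delta$. The lower bound on $q_t$ is obtained by using, with probability $1/2$, a uniformly random constant strategy instead of $\alpha^t$. This doubles $K$.
\end{proof}

\subsection{Sparse jumps on cubes}\label{sec:cubes}
The \emph{scale} of a positive integer $N$ is $\lfloor\log_2N\rfloor$, and that of a dyadic interval or cube is the scale of its side length. Fix a dyadic cube $Q^\circ\subset\Z^k$. All scales in this subsection are at most that of $Q^\circ$. We write $Q_n(x)$ for the dyadic cube of scale $n$ that contains $x$, and $\Sigma x$ for the sum of the coordinates of $x$.

A \emph{family of jumps} in $Q^\circ$ is a finite family of tuples $(x_j,N_j^-,N_j^+,\beta_j)$. Here $x_j\in Q^\circ$, the positive integers $N_j^-<N_j^+$ have scales $n_j^-\leq n_j^+$, and the weights $\beta_j\geq0$ satisfy $\sum_{j:x_j=x}\beta_j\leq1$ for every $x$. For a function $\Phi$ on $\Z\times Q^\circ$ put
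\[
\Delta_j\Phi=\big(\E_{d\in[N_j^+]}-\E_{d\in[N_j^-]}\big)\Phi(\Sigma x_j+d,x_j).
\]
Each jump has two \emph{halves} $(x_j,N_j^\pm)$, of scale $n_j^\pm$ and weight $\beta_j$. For a dyadic cube $Q$ of scale $n$, consider the halves of scale $n$ located within $\ell^\infty$-distance $2^{n+1}$ of $Q$. Let $\rho(Q)$ be $2^{-n}$ times the largest total weight of those among them that lie on one axis-parallel line.

\begin{definition}
A family of jumps is \emph{$(\tau,H)$-admissible} if for every $j$ the numbers $\rho_n=\rho(Q_n(x_j))$ satisfy
\[
\max_n\rho_n\leq\tau,\quad\sum_{n_j^-\leq n\leq n_j^+}\rho_n\leq\tau,\quad\sum_n\rho_n\leq H,\quad\#\{n:\rho_n>0\}\leq e^H .
\]
\end{definition}

A subfamily that is a family of jumps in a dyadic subcube is again admissible there.

\begin{definition}
Let $r\in\{0,\dots,k\}^k$. A \emph{labelled product} of type $r$ and size at most $H$ is a function
\[
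\Phi(y,x)=\prod_{u=1}^k\ \prod_{e\subset[k]\setminus\{u\},\ |e|<r_u}F_{u,e}\big(y,x_e,\iota_u(x)\big).
\]
Here $\iota_u$ is a label of size at most $H$ on $Q^\circ$ that does not depend on $x_u$. The function $F_{u,e}$ is defined for all $y\in\Z$, all $x_e\in\Z^e$, and all letters, and is bounded by one.
\end{definition}

\begin{proposition}\label{prop:cube}
Let $0<\tau\leq1$. For every $(\tau,H)$-admissible family of jumps and every labelled product $\Phi$ of size at most $H$,
\[
\Lambda:=\frac1{|Q^\circ|}\sum_j\beta_j|\Delta_j\Phi|\lesssim H\tau^c .
\]
\end{proposition}

\begin{proof}
We use induction on $r_1+\dots+r_k$. If this sum vanishes, then $\Phi\equiv1$ and $\Lambda=0$. Otherwise choose $u$ with $r_u$ maximal. Let $r'$ be obtained from $r$ by decreasing $r_u$ by one, and suppose that the estimate holds for type $r'$ with exponent $c'\leq1$. Let $0<\lambda\leq1/2$ be a parameter and $s=\lceil\log_2(1/\lambda)\rceil$. We will show that
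\begin{equation}\label{eq:rec}
\Lambda^2\lesssim\lambda+s\tau+(H/\lambda)^C\tau^{c'} .
\end{equation}
This suffices. Indeed, let $c''=c'/(C+2)$. If $H\tau^{c''}\leq1/2$, then the choice $\lambda=H\tau^{c''}$ gives $\Lambda^2\lesssim H\tau^{c''}$. Otherwise this bound follows from $\Lambda\leq2$.

\paragraph{Step 1: Cauchy--Schwarz.}
Write $x=(g,\xi)$, where $\xi=x_u$ and $g$ consists of the other coordinates. We also use $g$ to denote the corresponding line. Factor $\Phi(y,x)=\Phi_u(y,g)W(y,x)$, where $\Phi_u$ is the product of the factors $F_{u,e}$.

For a half $h$ of a jump $j$, located at $x_h=(g_h,\xi_h)$ and with length $N_h=N_j^\pm$, put
\[
\psi_h(t)=N_h^{-1}1_{t-\xi_h\in[N_h]},\qquad b_h=\pm\beta_j\operatorname{sign}(\Delta_j\Phi).
\]
Substituting $y=\Sigma g+t$, we have
\[
|Q^\circ|\Lambda=\sum_{g,t}\Phi_u(\Sigma g+t,g)\sum_{h:g_h=g}b_h\psi_h(t)W(\Sigma g+t,x_h).
\]
At most $3|Q^\circ|$ pairs $(g,t)$ contribute. Therefore
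\begin{equation}\label{eq:CS}
|Q^\circ|\Lambda^2\leq3\sum_{g,t}\ \sum_{h,h^*:\,g_h=g_{h^*}=g}b_hb_{h^*}\psi_h(t)\psi_{h^*}(t)\,W(\Sigma g+t,x_h)W(\Sigma g+t,x_{h^*}).
\end{equation}

\paragraph{Step 2: blocks of scales.}
For a dyadic cube $Q\subset Q^\circ$ define its \emph{index} as
\[
\Big\lfloor\lambda^{-1}\sum_{Q\subsetneq Q'\subset Q^\circ}\rho(Q')\Big\rfloor,
\]
the sum being over dyadic cubes. Let $B_j$ be the largest dyadic cube in $Q^\circ$ that contains $x_j$ and has the same index as $Q_{n_j^+}(x_j)$. Let $m_j\geq n_j^+$ be its scale. We call the cubes $B_j$ \emph{blocks}. Distinct blocks with the same index are disjoint, and at most $2H/\lambda$ indices occur. Hence
\begin{equation}\label{eq:overlap}
\text{every point lies in at most }2H/\lambda\text{ distinct blocks.}
\end{equation}
By the definition of the index and by admissibility,
\begin{equation}\label{eq:clock}
\sum_{n_j^-\leq n<m_j+s}\rho(Q_n(x_j))\leq\lambda+(s+1)\tau .
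\end{equation}

Say that $h^*$ is \emph{far above} $j$ if it lies on the line $g$ through $x_j$ and has scale at least $m_j+s$. Consider first the pairs in \eqref{eq:CS} in which neither half is far above the jump of the other. By symmetry suppose that $h$ is a half of $j$ and that its scale is at most the scale $n$ of $h^*$. Then $n_j^-\leq n<m_j+s$. For $t$ in the support of $\psi_h$, the sum of $|b_{h^*}|\psi_{h^*}(t)$ over the halves $h^*$ of this scale on this line is at most $\rho(Q_n(x_j))$. Since $\sum_h|b_h|\leq2|Q^\circ|$, these pairs contribute $O((\lambda+s\tau)|Q^\circ|)$ by \eqref{eq:clock}.

The remaining pairs form two disjoint symmetric classes. In the class in which $h^*$ is far above the jump of $h$, we recombine the two halves of each jump. Writing $x_j=(g_j,\xi_j)$, we see that its contribution is at most
\begin{multline}\label{eq:far}
\sum_j\beta_j\Big|\big(\E_{d\in[N_j^+]}-\E_{d\in[N_j^-]}\big)\,W(\Sigma x_j+d,x_j)\\
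\cdot\sum_{h^*\text{ far above }j}b_{h^*}\psi_{h^*}(\xi_j+d)\,W(\Sigma x_j+d,x_{h^*})\Big| .
\end{multline}

We now replace $\psi_{h^*}(\xi_j+d)$ by $\psi_{h^*}(t)$, where $t$ is any point of the $u$-th side of $B_j$. Let $h^*$ have scale $n$, so that $n\geq s$ and $|\xi_j+d-t|\leq3\cdot2^{n-s}$. The change is at most $2^{-n}$. It vanishes unless $\xi_j$ lies within $O(2^{n-s})$ of an endpoint of the support of $\psi_{h^*}$, and such jumps on the line of $h^*$ have total weight $O(2^{n-s})$. Summing over $h^*$ shows that the total error is $O(2^{-s}|Q^\circ|)=O(\lambda|Q^\circ|)$.

Let $\iota=(\iota_v)_{v\neq u}$. For $\xi^*\in\Z$ and a value $a$ of $\iota$, put
\[
W_{\xi^*,a}(y,x)=\prod_{v\neq u}\prod_eF_{v,e}\big(y,(g,\xi^*)_e,a_v\big),\qquad x=(g,\xi).
\]
For a block $B$ of scale $m$ and a line $g$ that meets $B$, put
\begin{align*}
L_{B,g}(\xi^*,a)&=\sum_{j:\,B_j=B,\ g_j=g}\beta_j\big|\Delta_j(W\cdot W_{\xi^*,a})\big|\leq2^{m+1},\\
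\nu^B_{g,t}(\xi^*)&=\sum_{h^*\text{ of scale}\geq m+s,\ x_{h^*}=(g,\xi^*)}|b_{h^*}|\psi_{h^*}(t).
\end{align*}
We average over $t$ in the $u$-th side of $B$ and use the triangle inequality. Up to the above error, \eqref{eq:far} is at most
\begin{equation}\label{eq:atoms}
\sum_B\E_t\sum_g\sum_{\xi^*}\nu^B_{g,t}(\xi^*)\,L_{B,g}\big(\xi^*,\iota(g,\xi^*)\big).
\end{equation}

\paragraph{Step 3: simulation of the old labels.}
Apply Corollary~\ref{cor:sim} on $Q^\circ$, with $V=[k]\setminus\{u\}$, the labels $\iota$, and $\delta=\lambda^2/H$. Take $w_n$ to be the total weight of the halves of scale $n$ at a given point. Then $K\leq(H/\lambda)^C$ and $\nu^B_{g,t}\leq\nu_{g,t}$.

Split the restriction of $\nu^B_{g,t}$ to $\{\iota(g,\cdot)=a\}$ into two non-negative parts. The first, $\nu'_a$, has mass at most $Kq_t(a|g)$. The second has mass at most $(\nu_{g,t}\{\iota(g,\cdot)=a\}-Kq_t(a|g))_+$. The second parts contribute to \eqref{eq:atoms} at most
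\[
2\sum_B\sum_{(g,t)\in B}\sum_a\big(\nu_{g,t}\{\iota(g,\cdot)=a\}-Kq_t(a|g)\big)_+\lesssim\frac H\lambda\,\delta\,|Q^\circ|=\lambda|Q^\circ|,
\]
where we have used \eqref{eq:overlap}.

\paragraph{Step 4: the new label.}
Fix $B$ and $t$. A half of scale $n$ can contribute to some $\nu^B_{g,t}$ only if the cube of scale $n$ that contains $B$ has $\rho>0$. By admissibility there are at most $e^H$ such scales, and we may suppose that there is at least one. Let $\omega$ be the average, over these scales, of the uniform probability measures on $[t-2^{n+1},t)\cap\Z$. Then $\omega$ does not depend on $g$, and $\nu^B_{g,t}\leq4e^H\omega$. Consequently the measure $\nu'=\nu'_a/(Kq_t(a|g))$ has mass at most one and satisfies $\nu'\leq P\omega$, where $P=\lceil8e^{kH}\rceil$.

Let $\xi^1,\dots,\xi^P$ be independent samples from $\omega$. For every function $L\geq0$ and every $z>0$,
\[
\nu'\{L>z\}\leq\min\big(1,P\omega\{L>z\}\big)\leq2\,\Prob\big(\max_iL(\xi^i)>z\big).
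\]
Integrating in $z$ and summing over $a$ and $g$, we obtain
\begin{equation}\label{eq:pool}
\sum_g\sum_a\sum_{\xi^*}\nu'_a(\xi^*)L_{B,g}(\xi^*,a)\leq2K\,\E\sum_g\max_{i\leq P}L_{B,g}\big(\xi^i,\alpha^t(g)\big),
\end{equation}
where the expectation is over $\alpha^t$ and the samples.

Fix $\alpha=\alpha^t$ and the samples, and let $i(g)$ attain the maximum. The last sum equals $\sum_{j:B_j=B}\beta_j|\Delta_j\Phi'|$, where
\[
\Phi'(y,x)=W(y,x)\,W_{\xi^{i(g)},\alpha(g)}(y,x).
\]
We claim that $\Phi'$ is a labelled product on $B$ of type $r'$ and size $O(H)$. Define new labels
\[
\iota_v'(x)=(\iota_v(x),\alpha_v(g))\quad(v\neq u),\qquad\iota_u'(x)=(i(g),\alpha(g)).
\]
They have size $O(H)$, and $\iota'_v$ does not depend on $x_v$ for any $v\in[k]$. The factors of $W$ keep their indices $(v,e)$. Now consider the copy of $F_{v,e}$ in the second product.
\begin{itemize}
\item If $u\notin e$, then it is a function of $y$, $x_e$, and $\iota_v'$, and it also keeps the index $(v,e)$.
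\item If $u\in e$, then it is a function of $y$, $x_{e\setminus\{u\}}$, and $\iota_u'$. We give it the index $(u,e\setminus\{u\})$. This is allowed because $|e\setminus\{u\}|<r_v-1\leq r_u-1$.
\end{itemize}
Multiplying factors with equal indices proves the claim.

The jumps with $B_j=B$ form an admissible family in $B$. By the induction hypothesis, \eqref{eq:pool} is $O(KH\tau^{c'}|B|)$. Summing over the blocks with \eqref{eq:overlap} and collecting all terms gives \eqref{eq:rec}.
\end{proof}

\subsection{Sparse jumps on the line}\label{sec:line}
From now on, until the final transference, $f_1,\dots,f_k$ are functions on $\Z$ bounded by one and
\[
A_N(w)=\E_{d\in[N]}\prod_{i=1}^kf_i(w+\ell_id).
\]
We write $N\sim I$ if $|I|\leq N<2|I|$, and $I(w,N)$ for the dyadic interval $I\ni w$ with $N\sim I$. Families of jumps $(w_j,N_j^-,N_j^+,\beta_j)$ in a dyadic interval $I^\circ$ are defined as in \S\ref{sec:cubes}.

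\begin{proposition}\label{prop:line}
Suppose that a family of jumps in $I^\circ$ has the following properties, for some $J\geq1$ and $\theta>0$.
\begin{enumerate}
\item The distinct intervals among the $I(w_j,N_j^\pm)$ have total length at most $J|I^\circ|$.
\item For each dyadic interval $I\subset I^\circ$, of scale $n$, the jumps with $w_j\in I$ and $n_j^-\leq n\leq n_j^+$ have total weight at most $\theta|I|$.
\end{enumerate}
Then
\[
\sum_j\beta_j\big|A_{N_j^+}(w_j)-A_{N_j^-}(w_j)\big|\lesssim\theta^c\log(2+J)\,|I^\circ| .
\]
\end{proposition}

\begin{proof}
We may assume that $\theta$ is small. Let $D=3\sum_i|\ell_i|$. Let $\rho_n(w)$ be $2^{-n}$ times the total weight of the halves of scale $n$ within distance $D2^n$ of $w$. The hypotheses give $\rho_n(w)\lesssim\theta$ and
\[
\sum_w\sum_n\rho_n(w)\lesssim|I^\circ|,\qquad\sum_w\#\{n:\rho_n(w)>0\}\lesssim J|I^\circ| .
\]
Moreover, we can expand $\rho_n$ as a sum over halves, sum first over $j$, and use the second hypothesis. This gives
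\[
\sum_j\beta_j\sum_{n_j^-\leq n\leq n_j^+}\rho_n(w_j)\lesssim\theta|I^\circ| .
\]
Let $M\geq2$. Discard the jumps for which
\[
\sum_n\rho_n(w_j)>M,\quad\text{or}\quad\#\{n:\rho_n(w_j)>0\}>MJ,\quad\text{or}\quad\sum_{n_j^-\leq n\leq n_j^+}\rho_n(w_j)>\theta^{1/2}.
\]
By Markov's inequality their total weight is $O((M^{-1}+\theta^{1/2})|I^\circ|)$.

Let $Q^\circ=[0,|I^\circ|)^k\cap\Z^k$. For $z\in\Z$ put $w_z(x)=z+\sum_v\ell_vx_v$ and
\[
\Phi_z(y,x)=\prod_{u=1}^kf_u\Big(z+\ell_uy+\sum_{v\neq u}(\ell_v-\ell_u)x_v\Big).
\]
This is a labelled product with trivial labels, and
\[
\Phi_z(\Sigma x+d,x)=\prod_uf_u(w_z(x)+\ell_ud).
\]
For each $z$, place at $x\in Q^\circ$ a copy of every remaining jump with $w_j=w_z(x)$. Since the $\ell_v$ are non-zero, $w_z$ is injective on every axis-parallel line. Therefore the resulting family satisfies
\begin{equation}\label{eq:lines}
\rho(Q_n(x))\leq\rho_n(w_z(x)).
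\end{equation}
So it is $(\tau,H)$-admissible with $\tau\lesssim\theta^{1/2}$ and $H\lesssim M\log(2+J)$.

Each jump is copied for exactly $|Q^\circ|$ pairs $(z,x)$, and only $O(|I^\circ|)$ values of $z$ occur. Summing Proposition~\ref{prop:cube} over $z$, we bound the contribution of the remaining jumps by $O(M\log(2+J)\theta^{c/2}|I^\circ|)$. It remains to take $M=\theta^{-c/4}$.
\end{proof}

Proposition~\ref{prop:cube} also covers the products that arise from $k$ commuting transformations. What fails for them is \eqref{eq:lines}: different lines through a cube can carry their jumps at different scales, so that the maximum over lines need not be summable over scales.

\subsection{Stopping intervals}
For a dyadic interval $P$ and $0<\eta\leq1/2$ we define a family $\St(P,\eta)$ of dyadic subintervals, proceeding from larger to smaller scales. It contains $P$. A dyadic interval $I\subsetneq P$ is added if
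\[
\E_{w\in I}\max_{N\sim I}\big|A_N(w)-A_{|I^*|}(w)\big|>\eta,
\]
where $I^*$ is the smallest member of the family that strictly contains $I$.

\begin{lemma}\label{lem:pack}
The members of $\St(P,\eta)$ have total length at most $\eta^{-C}|P|$.
\end{lemma}

\begin{proof}
The \emph{generation} of a member is the number of members that strictly contain it. Let $S_i$ be the total length of generation $i$, so that $S_0\geq S_1\geq\cdots$. Let $D\geq2$ be an integer. For each member $I$ of generation $1,\dots,D$ and each $w\in I$, take the jump $(w,N,|I^*|,1/D)$, where $N\sim I$ attains the above maximum.

For any $w$ and $n$, at most two of the jumps at $w$ satisfy $n_j^-\leq n\leq n_j^+$. So Proposition~\ref{prop:line} applies with $\theta=2/D$ and $J=D+1$, and gives
\[
\eta S_D\leq\frac\eta D\sum_{i=1}^DS_i\lesssim D^{-c}\log(D+3)\,|P| .
\]
Thus $S_D\leq|P|/2$ for some $D\leq\eta^{-C}$ that depends only on $\eta$ and the $\ell_i$. Inside a member $I$ the family coincides with $\St(I,\eta)$. By iteration $S_{mD}\leq2^{-m}|P|$, and the total length is at most $2D|P|$.
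\end{proof}

\subsection{Chaining}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a dyadic interval $I^\circ$ and an integer $p_0\geq1$. We consider only $w\in I^\circ$ and $N<2|I^\circ|$.

Let $\St_{p_0}=\St(I^\circ,2^{-p_0})$. Given $\St_p$, let $\St_{p+1}$ consist of the dyadic intervals $I\subset I^\circ$ such that $I\in\St(P,2^{-p-1})$, where $P$ is the smallest member of $\St_p$ that contains $I$. Then $\St_p\subset\St_{p+1}$. By Lemma~\ref{lem:pack}, the total length of $\St_p$ is at most $2^{Cp^2}|I^\circ|$, and that of $\St_{p_0}$ is at most $2^{Cp_0}|I^\circ|$.

Put $\Le_p(w)=\{N:I(w,N)\in\St_p\}$, and let $N_p=N_p(w)$ be the least element of $\Le_p(w)$ that is at least $N$. If $I(w,N)\in\St_p$, then $N_p=N$. Otherwise $N_p$ is the length of the smallest member of $\St_p$ that contains $I(w,N)$. Hence, by construction,
\begin{equation}\label{eq:approx}
\E_{w\in I}\max_{N\sim I}\big|A_N(w)-A_{N_p}(w)\big|\leq2^{-p}\quad\text{for every dyadic }I\subset I^\circ .
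\end{equation}
Only finitely many values $A_N(w)$ are involved, so $A_{N_p}(w)=A_N(w)$ for large $p$. Since $(N_{p+1})_p=N_p$, it follows that
\begin{equation}\label{eq:chain}
|A_N(w)-A_{N_{p_0}}(w)|\leq\sum_{p\geq p_0}D_p(w),\qquad D_p(w):=\max_{N\in\Le_{p+1}(w)}|A_N(w)-A_{N_p}(w)| .
\end{equation}

Fix $p$ and $\epsilon>0$. To each $w$ with $D_p(w)>\epsilon$ we attach one jump of weight one. Choose $N^-\in\Le_{p+1}(w)$ such that $|A_{N^-}(w)-A_M(w)|>\epsilon$, where $M=(N^-)_p$. Let $N^+\leq M$ be the least element of $\Le_{p+1}(w)$ that exceeds $N^-$ and satisfies $|A_{N^+}(w)-A_M(w)|\leq\epsilon/2$. Then $|A_{N^+}(w)-A_{N^-}(w)|>\epsilon/2$, and
\begin{equation}\label{eq:excursion}
|A_N(w)-A_{N_p}(w)|>\epsilon/2\quad\text{for all }N\in\Le_{p+1}(w)\cap[N^-,N^+).
\end{equation}

We check the second hypothesis of Proposition~\ref{prop:line}. Call $w\in I$ \emph{bad in $I$} if $\max_{N\sim I}|A_N(w)-A_{N_p}(w)|>\epsilon/2$. By \eqref{eq:approx}, the proportion of bad points in any dyadic interval is at most $2^{1-p}/\epsilon$. Let $\mathcal M_n$ be the family of maximal intervals among the members of $\St_{p+1}$ of scale at most $n$. These intervals are disjoint.

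Let $n^\pm$ be the scales of $N^\pm$. If $n^-\leq n<n^+$, or if $n^-=n=n^+$, then $w$ lies in a member of $\mathcal M_n$ of scale at least $n^-$, and it is bad in that member by \eqref{eq:excursion}. If $n^-<n=n^+$, then the same holds with $\mathcal M_{n-1}$. So the second hypothesis holds with $\theta=2^{2-p}/\epsilon$. The first holds with $J=2^{C(p+1)^2}$, since the intervals $I(w,N^\pm)$ belong to $\St_{p+1}$. We obtain
\[
\#\{w:D_p(w)>\epsilon\}\lesssim\epsilon^{-1}(2^{-p}/\epsilon)^c\,p^2\,|I^\circ| .
\]

We may assume that $c\leq1$. With $\epsilon=2^{-cp/4}$, the right-hand side is $O(p^22^{-cp/2}|I^\circ|)$. Both this bound and $\epsilon$ are summable in $p$. By \eqref{eq:chain} we can therefore choose $p_0\lesssim\log(1/\delta)$ so that, outside a set of at most $\delta|I^\circ|/2$ points,
\[
|A_N(w)-A_{N_{p_0}}(w)|\leq\delta/4\quad\text{for all }N<2|I^\circ| .
\]
By Markov's inequality, outside a further set of at most $\delta|I^\circ|/2$ points, $w$ lies in at most $\delta^{-C}$ members of $\St_{p_0}$.

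For the remaining $w$, the set $\Le_{p_0}(w)$ is a union of at most $\delta^{-C}$ ranges $[2^n,2^{n+1})$. Since $|A_{N+1}-A_N|\leq2/(N+1)$, the total variation of $A_N(w)$ along $\Le_{p_0}(w)$ is at most $4\delta^{-C}$. The map $N\mapsto N_{p_0}$ is monotone and turns $\delta$-jumps into $\delta/2$-jumps. Hence $(A_N(w))_{N<2|I^\circ|}$ has at most $8\delta^{-C-1}$ $\delta$-jumps.

We finish by Calder\'on's transference \cite{Cal}. Apply what we have proved to the functions $w\mapsto f_i(T^wx)$, for which $A_N(w)=A_N(T^wx)$, and integrate in $x$. Since $T$ preserves $\mu$, the set of $x$ for which $(A_N(x))_{N<2|I^\circ|}$ has more than $8\delta^{-C-1}$ $\delta$-jumps has measure at most $\delta$. These sets increase with $|I^\circ|$. Letting $|I^\circ|\to\infty$ and enlarging $C$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose first that the $f_i$ are bounded by one. By Theorem~\ref{thm:main} and the Borel--Cantelli lemma, for almost every $x$ the sequence $(A_N(x))_N$ has at most $2^{Cp}$ $2^{-p}$-jumps for all large $p$. Grouping increments by their dyadic size shows that its $r$-variation is finite for $r>C$. In particular it converges. Bounded functions reduce to this case by scaling.

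In general, let $f_i^M$ be the truncation of $f_i$ at height $M$. By H\"older's inequality and Birkhoff's theorem,
\[
\limsup_N\big|A_N[f_1,\dots,f_k]-A_N[f_1^M,\dots,f_k^M]\big|
\leq\sum_i[f_i-f_i^M]_i\prod_{j\neq i}[f_j]_j
\]
almost everywhere. Here $[f]_i=\E(|f|^{p_i}\mid\mathcal I_i)^{1/p_i}$, where $\mathcal I_i$ is the $\sigma$-algebra of $T^{\ell_i}$-invariant sets, and $[f]_i=\|f\|_\infty$ if $p_i=\infty$. The right-hand side tends to zero almost everywhere as $M\to\infty$.
\end{proof}

\end{document}
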